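\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title{The Secrecy Capacity Region of Security Embedding Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the two-level security wiretap channel of Ly, Liu and Blankenship. The eavesdropper is either strong or weak, and the weak one is degraded with respect to the strong one. A high-security message must be hidden from both, and a low-security message from the weak one only. The secrecy capacity region is known whenever the legitimate receiver is comparable, by degradedness, with one of the eavesdroppers. It is shown here that the remaining case has no computable solution. For finite memoryless channels with rational transition probabilities, no algorithm approximates the region to within any fixed number of bits. The same holds for the largest high-security rate that can be embedded at no cost in total rate. Consequently, the region has no single-letter or finite-letter characterization with computable cardinality bounds. The proof uses the two secrecy constraints, together with two-source extractors, to force every nearly optimal code to contain an approximate solution of a system of equations in permutations.
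\end{abstract}

\section{Introduction}

The secrecy capacity of a wiretap channel with a known eavesdropper has a single-letter formula \cite{Wyn,CK}. A transmitter, however, seldom knows how strong its eavesdropper is. One response is to design for the worst case, as in the compound wiretap channel \cite{LKPS}. Ly, Liu and Blankenship \cite{LLB} proposed a more flexible one, \emph{security embedding}: a single code keeps all of its bits secret from a weak eavesdropper, and a designated part of them secret from a strong one. The basic question is how the two secure rates trade off.

The answer is known under ordering assumptions. In \cite{LLB}, the secrecy capacity region was found for discrete memoryless channels in which the weak eavesdropper is also degraded with respect to the legitimate receiver, and for scalar and parallel Gaussian channels. Related layered secrecy problems have been solved for degraded broadcast channels \cite{ZLLS}. For an arbitrary legitimate receiver, \cite{LLB} gave an inner bound and left the region open. There are good reasons to expect a formula. Since the two eavesdroppers are ordered, the worst-case problem is an ordinary wiretap problem. The largest high-security rate and the largest total rate are each given by the Csisz\'ar--K\"orner formula.

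The main result of this paper is that the tradeoff between these two computable quantities is \emph{uncomputable}. From any Turing machine we construct a finite memoryless channel and a rate pair. The pair is achievable if the machine halts, and otherwise it violates a valid converse by one bit. Hence no improvement of the inner bound of \cite{LLB} by further auxiliary random variables of bounded size can be tight in general. Moreover, every computable family of outer bounds is loose on some channel.

Computability was proposed as a test of single-letterization by K\"orner \cite{Kor}. Uncomputability is known for channels with memory \cite{EP,BSP}, and Agarwal \cite{Aga} used it to exclude finite-letter formulas for them. Undecidability is known for network coding \cite{Li22} and for limits of entropy functions \cite{Yas}, where the number of terminals or variables grows with the instance. Mestel \cite{Mes} derived the uncomputability of an entanglement-assisted capacity from $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. For the classical broadcast channel, Marton's inner bound was recently shown to be suboptimal \cite{HLL}. The channels in this paper are classical and memoryless, with one input and three outputs, two of which are ordered. Our source of hardness is the theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} on subgroup tests, which underlies their refutation of the Aldous--Lyons conjecture.

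The idea of the construction is as follows. Secrecy from the weak eavesdropper forces the transmitter to inject noise. Secrecy from the strong eavesdropper forces this noise to be independent of the data. The channel combines data and noise through \emph{two-source extractors} \cite{CG}, producing several sequences that are each forced to be nearly uniform but may still be correlated. The strong eavesdropper observes these sequences faintly. To minimize the leakage, the transmitter must make certain sequences \emph{permuted copies} of others, and linear relations built into the channel make the permutations satisfy prescribed equations.

The paper is organized as follows. Sec.~\ref{sec:rev} reviews the model, and Sec.~\ref{sec:main} states the results. Sec.~\ref{sec:blocks} develops three building blocks. In Sec.~\ref{sec:hard} they are assembled into a channel and the main theorem is proved. Sec.~\ref{sec:con} contains some closing remarks. The proofs of three lemmas are deferred to the appendices.

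\section{Two-Level Security Wiretap Channel: A Review}\label{sec:rev}

Consider a discrete memoryless channel $p(y,z_1,z_2|x)$ for which
\begin{equation}
X\rightarrow Z_1\rightarrow Z_2 \label{eq:mk}
\end{equation}
is a Markov chain. Independent uniform messages $M_1$ and $M_2$, of rates $R_1$ and $R_2$, are mapped to $X^n$ by a stochastic encoder. The pair $(R_1,R_2)$ is \emph{achievable} if, along some sequence of codes, $M=(M_1,M_2)$ is recovered from $Y^n$ with vanishing error probability and
\[
\tfrac1n I(M_1;Z_1^n)\rightarrow0,\qquad \tfrac1n I(M_1,M_2;Z_2^n)\rightarrow0 .
\]
The \emph{secrecy capacity region} $\mathcal R$ is the closure of the set of achievable pairs. Rates are in bits.

We need two facts from \cite{LLB}. First, by \cite[Th.~1]{LLB} with constant $U$, applied to blocks of $n$ letters, $\mathcal R$ contains every nonnegative pair with
\begin{equation}
\begin{array}{rcl}
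nR_1&\le& I(V;Y^n)-I(V;Z_1^n)\\
n(R_1+R_2)&\le& I(V;Y^n)-I(V;Z_2^n)
\end{array}\label{eq:inner}
\end{equation}
for some $V\rightarrow X^n\rightarrow(Y^n,Z_1^n,Z_2^n)$. Second, for any sequence of reliable and secure codes, \eqref{eq:inner} holds with $V=M$ up to $o(n)$. This follows from Fano's inequality and $H(M_1|Z_1^n)\le H(M|Z_1^n)$.

If $X\rightarrow Y\rightarrow Z_2$, then $\mathcal R$ has a single-letter description \cite[Th.~3]{LLB}. If $X\rightarrow Z_1\rightarrow Y$, then $R_1=0$ and $\mathcal R$ is given by \cite{CK}. Together these cover every channel in which $Y$ is comparable, by degradedness, with $Z_1$ or with $Z_2$.

Let $C_\Sigma$ be the maximum of $R_1+R_2$ over $\mathcal R$, and define
\[
R_{\rm emb}:=\max\{R_1:(R_1,C_\Sigma-R_1)\in\mathcal R\},\qquad J:=\max_{\mathcal R}\,(2R_1+R_2).
\]
Thus $R_{\rm emb}$ is the largest rate that can be embedded without loss of total rate. The quantity $J/2$ is the largest \emph{expected} secure rate when the two eavesdroppers are equally likely.

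\section{Main Results}\label{sec:main}

In the statements below, a \emph{channel} has finite alphabets and rational transition probabilities, and satisfies \eqref{eq:mk}.

\begin{theorem}\label{thm:main}
There is an algorithm that, given a Turing machine $\TM$, outputs a channel, its sum capacity $C_\Sigma$ (an integer), and an integer $\tau$ such that:
\begin{enumerate}
\item if $\TM$ halts, then $(\tau+1,\,C_\Sigma-\tau-1)\in\mathcal R$;
\item if $\TM$ does not halt, then $2R_1+R_2\le C_\Sigma+\tau$ for all $(R_1,R_2)\in\mathcal R$.
\end{enumerate}
\end{theorem}

The proof is given in Sec.~\ref{sec:hard}. Grouping $N$ channel uses into one multiplies $\mathcal R$ by $N$, so the gap of one bit can be replaced by any constant. The following corollary is then immediate from the undecidability of the halting problem.

\begin{coro}
No algorithm approximates $J$ or $R_{\rm emb}$ to within a fixed additive constant for all channels. In particular, none approximates $\mathcal R$ to within a fixed Hausdorff distance.
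\end{coro}

By a \emph{finite-letter formula} we mean an algorithm that assigns to each channel a block length $\ell$, finitely many auxiliary random variables with specified finite alphabets, and finitely many non-strict linear inequalities. The inequalities have rational coefficients and involve $R_1$, $R_2$ and joint entropies of the auxiliaries and $(X^\ell,Y^\ell,Z_1^\ell,Z_2^\ell)$; they may therefore include Markov conditions. The formula describes the closed convex hull of the nonnegative pairs that satisfy the inequalities for some joint law of the auxiliaries and $X^\ell$.

\begin{coro}
Suppose an algorithm, given a channel, prints a finite or infinite list of rational upper bounds on $J$. Then there is a channel for which every printed bound is at least $J+1$. Furthermore, no finite-letter formula describes $\mathcal R$ for all channels.
\end{coro}

\emph{Proof:} If the first claim failed, then on the channel of Theorem~\ref{thm:main} the algorithm would print a number below $C_\Sigma+\tau+1$ exactly when $\TM$ does not halt. The non-halting machines would then be recursively enumerable, which is false.

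For the second claim we argue as in \cite{Aga}. Suppose a formula describes $\mathcal R$, and let $\beta>J$ be rational. Then no point of the compact set of joint laws and rate pairs in $[0,\log|\mathcal X|]^2$ satisfies both the inequalities and $2R_1+R_2\ge\beta$. Entropy has a computable modulus of continuity, so a search over finer and finer grids eventually certifies this. Running these searches for all $\beta$ in parallel lists upper bounds that approach $J$, contradicting the first claim. \hfill$\square$

\section{Building Blocks}\label{sec:blocks}

Fix a Turing machine $\TM$. The letter $C$ denotes positive constants that can be computed from $\TM$ and may change from line to line. They never depend on $n$ or on the parameters $\rho$, $\delta$ and $k$ introduced below. Binary vectors are added over $\F$, and $h$ is the binary entropy function. The \emph{deficiency} of a random vector $\xi\in\F^N$ given $\Omega$ is
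\[
d(\xi|\Omega):=N-H(\xi|\Omega)\ge0 .
\]
It obeys the chain rule, and $d(\xi|\Omega,\Omega')=d(\xi|\Omega)+I(\xi;\Omega'|\Omega)$.

\subsection{Test Words}

The following is \cite[Ths.~7.3 and 7.4, Cor.~7.5]{BCLV}, with Theorem~7.4 proved in \cite{BCV}. We have merged the finitely many challenges of the subgroup test into one.

\begin{theorem}[\cite{BCLV,BCV}]\label{thm:bclv}
From $\TM$ one can compute a finite nonempty set $\mathcal G$, a finite subset $\mathcal K$ of the free group on $\mathcal G$, a family $\mathcal A$ of subsets of $\mathcal K$, and a rational $\lambda>0$ with the following property. For an action $\sigma$ of the free group on a finite nonempty set, call a point $x$ \emph{accepted} if $\{w\in\mathcal K:\sigma(w)x=x\}\in\mathcal A$. If $\TM$ halts, then in some action all points are accepted. Otherwise, in every action at least a fraction $\lambda$ of the points are not accepted.
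\end{theorem}

A \emph{partial permutation matrix} is a $0$--$1$ matrix with at most one $1$ in each row and each column. The next lemma restates Theorem~\ref{thm:bclv} algebraically and is proved in Appendix~\ref{app:poly}.

\begin{lemma}\label{lem:poly}
From $\TM$ one can compute finitely many polynomials over $\F$ in noncommuting variables $P_j$, and a rational $\eta>0$, such that:
\begin{enumerate}
\item if $\TM$ halts, the polynomials have a common zero in $n\times n$ partial permutation matrices for some $n\ge1$;
\item otherwise, for every $n$ and all $n\times n$ partial permutation matrices $P_j$, one of the polynomials evaluates to a matrix of rank at least $\eta n$.
\end{enumerate}
\end{lemma}

We now describe a circuit that evaluates these polynomials on a vector. A \emph{gate} $\gamma$ is an occurrence of a variable in a monomial of one of the polynomials, and $j(\gamma)$ is the index of that variable. A \emph{test word} consists of one bit $u$ and $m$ \emph{pairs} $(f_e,g_e)\in\F^2\times\F^2$. There is a reference pair $(f_j,g_j)$ for each variable. For each gate there are three share pairs $(f_{\gamma,l},g_{\gamma,l})$ and three check pairs $(f^*_{\gamma,l},g^*_{\gamma,l})$, $l=1,2,3$.

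Let ${\rm out}_\gamma$ be the first bit of $g_{\gamma,1}+g_{\gamma,2}+g_{\gamma,3}$. Let ${\rm in}_\gamma$ be $u$ if $\gamma$ is the rightmost gate of its monomial, and the output of the next gate to the right otherwise. The \emph{value} of a monomial is the output of its leftmost gate, or $u$ for the monomial $1$. Let $\mathcal S$ be the linear space of test words that satisfy
\begin{gather}
f_{\gamma,1}+f_{\gamma,2}+f_{\gamma,3}=({\rm in}_\gamma,0)\label{eq:share}\\
f^*_{\gamma,l}=f_{\gamma,l}+f_{j(\gamma)},\qquad g^*_{\gamma,l}=g_{\gamma,l}+g_{j(\gamma)}\label{eq:check}\\
\text{the values of the monomials of each polynomial sum to }0.\label{eq:zero}
\end{gather}

The \emph{probes} $L_1,\ldots,L_r$ are the following linear maps on $\mathcal S$: the bit $u$, and all the maps $(\varphi,\varphi')$ with $\varphi\in\{f_e,g_e\}$, $\varphi'\in\{f_{e'},g_{e'}\}$ and $e\ne e'$. Let $d_t\in\{1,4\}$ be the number of output bits of $L_t$. For a sequence $S^n\in\mathcal S^n$, probes act letter by letter. We then regard $u$ as a vector in $\F^n$, and $f_e,g_e$ as vectors in $\F^{2n}$ with the first bits of all letters listed first.

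\begin{lemma}\label{lem:test}
(a) Suppose the polynomials have a common zero in $n\times n$ partial permutation matrices. Then there are $2n\times2n$ permutation matrices $\Pi_e$ and linear maps
\[
\Gamma_t:\F^{nd_t}\rightarrow\mathcal C:=\{S^n\in\mathcal S^n:\ g_e=\Pi_ef_e\text{ for all }e\}
\]
such that $L_t\Gamma_t\xi=\xi$, and each coordinate of $\Gamma_t\xi$ is a sum of at most two bits of $\xi$.

(b) Let $S^n\in\mathcal S^n$ be random, and let $\Pi_e$ be permutation matrices determined by a random variable $\Omega$. Suppose $d(L_tS^n|\Omega)\le\epsilon n$ for all $t$ and $H(g_e+\Pi_ef_e|\Omega)\le\epsilon n$ for all $e$. Then at some $n\times n$ partial permutation matrices every polynomial has rank at most $C\epsilon n$.
\end{lemma}

\emph{Proof:} (a) Extend each $P_j$ to a $2n\times2n$ permutation matrix with upper left block $P_j$. Use it as $\Pi_e$ for the reference pair of $j$ and for all pairs of gates with $j(\gamma)=j$. Choose $u$ and the \emph{free vectors} $f_j,f_{\gamma,1},f_{\gamma,2}$ arbitrarily. Determine the rest, gate by gate, from \eqref{eq:share}, \eqref{eq:check} and $g_e=\Pi_ef_e$. Then ${\rm out}_\gamma=P_{j(\gamma)}{\rm in}_\gamma$, so \eqref{eq:zero} holds and the result lies in $\mathcal C$.

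For the probe $u$, take $u=\xi$ and let all free vectors be zero. For a probe $(\varphi,\varphi')$, take $u=0$. Then all gate inputs vanish and each $f_e$ is a nonempty sum of free vectors, with different sums for different $e$. Two distinct nonzero linear forms over $\F$ are independent. We can therefore obtain any prescribed $f_e=\alpha$ and $f_{e'}=\alpha'$ by letting each free vector be a fixed one of $0,\alpha,\alpha',\alpha+\alpha'$. To prescribe $g_e$, prescribe $f_e=\Pi_e^{-1}g_e$. In all cases each coordinate is a sum of at most two prescribed bits.

(b) Condition on a value of $\Omega$ for which all the $r+m$ quantities in the hypothesis are at most $(r+m)\epsilon n$. Call a random vector \emph{small} if its entropy is at most $C\epsilon n$. Sums and linear images of small vectors are small. For any matrix $Q$ we have
\begin{equation}
{\rm rank}\,Q\le H(Q\xi)+d(\xi).\label{eq:rank}
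\end{equation}
Consider a share pair $(f,g)$, its check pair, and the reference pair of its variable $j$, with matrices $\Pi$, $\Pi^*$ and $\Pi_j$. Adding the three small vectors $g_e+\Pi_ef_e$ and using \eqref{eq:check} shows that $(\Pi+\Pi^*)f+(\Pi_j+\Pi^*)f_j$ is small. Since $(f,f_j)$ is a probe, \eqref{eq:rank} gives ${\rm rank}(\Pi+\Pi_j)\le C\epsilon n$. Hence $g+\Pi_jf$ is small.

Let $P_j$ be the upper left $n\times n$ block of $\Pi_j$. Summing over the three shares and using \eqref{eq:share}, we find that ${\rm out}_\gamma+P_{j(\gamma)}{\rm in}_\gamma$ is small for every gate. By induction along each monomial and by \eqref{eq:zero}, $Qu$ is small whenever $Q$ is one of the polynomials evaluated at the $P_j$. Since $u$ is a probe, \eqref{eq:rank} completes the proof. \hfill$\square$

By part (a), every probe is surjective if $\TM$ halts. If some probe is not surjective, the algorithm of Theorem~\ref{thm:main} simply outputs a channel with constant outputs and $\tau=0$. From now on we assume that all probes are surjective.

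\subsection{Generating Test Words from Two Sources}

We next generate a test word from two inputs $A$ and $B$, which will play the roles of data and noise. To each probe $L_t$ we assign a finite set of \emph{slots of level $t$}, and to each slot $i$ a vector $v_i\in\mathcal S$:
\begin{itemize}
\item $d_t$ \emph{pinned} slots, whose vectors are mapped by $L_t$ to the $d_t$ unit vectors;
\item $\Lambda:=2(4m+1)$ \emph{free} slots for each vector in the kernel of $L_t$.
\end{itemize}
Let $k$ be a large even integer. A slot $i$ of level $t$ has an $A$-input $a_i$ of $k^t$ bits and a $B$-input $b_i$ of $k^{r+1-t}$ bits. Its \emph{output} is a bit $\Ext_t(a_i,b_i)$. Write $A=(A_0,A_1)$ and $B=(B_0,B_1)$ for the collections of all these inputs, where the subscript $0$ refers to pinned slots and $1$ to free slots. Define
\begin{equation}
S=S(A,B):=\sum_{t=1}^r\ \sum_{i\text{ of level }t}\Ext_t(a_i,b_i)\,v_i\ \in\mathcal S.\label{eq:S}
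\end{equation}

The input lengths increase with the level on one side and decrease on the other. As a result, the slots of other levels cannot be used to cancel the pinned outputs of level $t$. The next lemma, proved in Appendix~\ref{app:ext}, makes this precise. For any joint law of $(A^n,B^n)$, let
\[
\mathcal E:=I(A^n;B^n)+\tfrac12d(A_0^n)+\tfrac12d(B_0^n).
\]

\begin{lemma}\label{lem:ext}
Given a rational $\delta>0$, one can compute $k$ and functions $\Ext_t$ with $\Ext_t(0,0)=0$ such that, for every $n$, every joint law of $(A^n,B^n)$ and every $t$,
\[
d(L_tS^n|B^n)\le\delta n+4\mathcal E .
\]
\end{lemma}

\subsection{Faint Observations}

Let $0<\rho\le1/4$, and put
\[
\theta:=\rho^4,\qquad\kappa:=\frac{\rho^4}{2\ln2},\qquad\psi(x):=1-h\Big(\frac{1+x}2\Big)=\frac1{\ln2}\sum_{i\ge1}\frac{x^{2i}}{2i(2i-1)} .
\]
The series gives $\psi(x)\le x^2$, $\psi(\rho x)\le\rho^2\psi(x)$, $\psi(\rho^2)\ge\kappa$ and $\rho^2\psi(\rho)\le(1+C\rho^2)\kappa$.

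Let $K_s$ be the memoryless channel that flips each bit with probability $(1-\rho)/2$, and then keeps it with probability $s$ and erases it otherwise. Each use of $K_s$ has fresh randomness. For $\xi\in\F^N$, let $D(K_s\xi|\Omega)$ be the conditional relative entropy of the output, given $\Omega$, with respect to the output law of a uniform input. Equivalently, it is the deficiency given $\Omega$ of the noisy bits that are kept, averaged over the erasure pattern. It obeys the chain rule, and
\begin{align}
I(\xi;K_s\xi|\Omega)&=sN\psi(\rho)-D(K_s\xi|\Omega)\label{eq:D1}\\
I(\zeta;K_s\xi|\Omega)&\le D(K_s\xi|\Omega,\zeta)\le sN\psi(\rho)\label{eq:D2}\\
D(K_s\xi|\Omega)&\le s\rho^2\,d(\xi|\Omega).\label{eq:D3}
\end{align}
The first two relations follow from $I(\zeta;K_s\xi|\Omega)=D(K_s\xi|\Omega,\zeta)-D(K_s\xi|\Omega)$. In the third, the factor $s$ comes from Shearer's inequality. The factor $\rho^2$ comes from Mrs.\ Gerber's lemma \cite{WZ} and $\psi(\rho x)\le\rho^2\psi(x)$.

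If $f,g\in\F^\nu$ each have deficiency at most $d'$ given $\Omega$, then the chain rule, \eqref{eq:D2} and \eqref{eq:D3} give
\begin{equation}
D(K_sf,K_tg|\Omega)\le st\,\rho^2\psi(\rho)\,\nu+(s+t)\rho^2d'.\label{eq:pair}
\end{equation}
When $f$ is uniform and $g$ is a permutation of $f$, the left side equals $st\,\psi(\rho^2)\nu$, so the bound is nearly tight. The next lemma shows that this is essentially the only such case. Its proof is in Appendix~\ref{app:rig}.

\begin{lemma}\label{lem:rig}
Given $C_1$, one can compute $C_2$ such that the following holds for all $\nu$ and all $\rho\le1/4$. Let $f,g\in\F^\nu$ each have deficiency at most $C_1\theta^2\nu$ given $\Omega$, and let
\[
D(K_\theta f,K_\theta g|\Omega)\ge(1-C_1\rho^2)\kappa\theta^2\nu .
\]
Let $\Omega'=(s,t,K_sf,K_tg)$, where $(s,t)$ is independent of $(f,g,\Omega)$ and uniform on $[2\theta,3\theta]^2$. Then there are a permutation matrix $\Pi$ and a vector $v$, both determined by $(\Omega,\Omega')$, such that $g+\Pi f+v$ has expected Hamming weight at most $C_2\rho\nu$.
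\end{lemma}

\section{A Channel That Encodes the Halting Problem}\label{sec:hard}

\subsection{Channel Model}

Let $\rho$ be a small rational number, to be fixed at the end of the proof, with $4m\theta<1$. Choose $k$ and the functions $\Ext_t$ by Lemma~\ref{lem:ext} with $\delta=\theta^2$. Write $|A|$ for the length of $A$ in bits. The channel input is
\[
X=(A,B,W,W'),\qquad W\in\F^{|B_0|},\quad W'\in\F^{|A_1|}.
\]
In each use, the channel draws independent fair bits $G$ and $G'$ and forms $S=S(A,B)$ by \eqref{eq:S}. It passes the $4m$ bits of the pairs of $S$ through $K_\theta$ to obtain $T$. The outputs are
\begin{equation}
\begin{array}{rcl}
Y&=&(A_0,\ W,\ G,\ W'+GA_1)\\
Z_1&=&(B,\ W,\ T)\\
Z_2&=&(G',\ B_0+G'W).
\end{array}\label{eq:ch}
\end{equation}
The transition probabilities are rational. Since $Z_2$ is a function of $Z_1$ and a fresh bit, \eqref{eq:mk} holds. Put
\[
c:=|A|+|B_0|,\qquad J_0:=2c-|B_0|-4m\theta\psi(\rho).
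\]

\subsection{Proof of Theorem~\ref{thm:main}}

We show that $C_\Sigma=c$, and that
\begin{align}
\TM\text{ halts}\ &\Longrightarrow\ R_{\rm emb}\ge J_0-c+2m\kappa\theta^2\label{eq:yes}\\
\TM\text{ does not halt}\ &\Longrightarrow\ J\le J_0+(1-\rho^2)\,2m\kappa\theta^2.\label{eq:no}
\end{align}
All variables below are blocks of $n$ letters, and the superscript $n$ is omitted.

\emph{Encoding.} Let $V=(A_0,W,W')$ and $B_0$ be independent and uniform. Let $A_1$ be a function of $A_0$ and $B_1$ a function of $B_0$.

Suppose that $\TM$ halts. Take $n$ from Lemma~\ref{lem:poly} and the maps $\Gamma_t$ from Lemma~\ref{lem:test}(a), and let $\xi_t\in\F^{nd_t}$ collect the pinned outputs of level $t$. In each letter, $\Gamma_t\xi_t$ differs from the contribution of the pinned slots of level $t$ to \eqref{eq:S} by an element of $\ker L_t$. This element is a linear function of at most $\Lambda$ bits of $\xi_t$. It is therefore a sum of at most $\Lambda$ terms, each a bit of $\xi_t$ times a fixed vector of $\ker L_t$. For each term, take a free slot of level $t$ with that vector, and copy into it the two inputs of the pinned slot that produced the bit. Give all unused slots the input $(0,0)$. This defines $A_1$ and $B_1$, and it yields
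\[
S=\sum_t\Gamma_t\xi_t\in\mathcal C .
\]

\emph{Decoding at the legitimate receiver.} The receiver sees $A_0$ and $W$. It computes $A_1$ from $A_0$ and then recovers $W'$. Thus $I(V;Y)=nc$.

\emph{Security at the eavesdroppers.} Since $B_0$ is uniform and independent of $V$, we have $I(V;Z_2)=0$. This and the decoding step also hold with $A_1=B_1=0$, whether or not $\TM$ halts. As $I(X;Y)\le H(Y|G)\le nc$ for every input, $C_\Sigma=c$.

For the strong eavesdropper, $I(V;Z_1)=n|B_0|+I(S;T|B)$. Because $S\in\mathcal C$, the $4mn$ observed bits form $2mn$ couples of equal bits. Sending one bit twice through $K_\theta$ is a symmetric channel of capacity $2\theta\psi(\rho)-\theta^2\psi(\rho^2)$. Hence
\[
I(S;T|B)\le n\,[4m\theta\psi(\rho)-2m\kappa\theta^2],
\]
and \eqref{eq:yes} follows from \eqref{eq:inner}.

\emph{A converse for arbitrary codes.} Let $\xi,\zeta$ be sequences of vectors, and let the fair bits $G$ be independent of $(\xi,\zeta,\Omega)$. The two values of $\xi+G\zeta$ for a pattern $G$ and for its complement together determine $(\xi,\zeta)$. Therefore
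\begin{equation}
H(\xi+G\zeta\,|\,G,\Omega)\ge\tfrac12H(\xi,\zeta|\Omega).\label{eq:half}
\end{equation}
For any code, with $M=(M_1,M_2)$, we have
\begin{align*}
I(M;Y)&=H(Y|G)-H(Y|G,M)\\
&\stackrel{(a)}\le nc-d(W)-d(A_0|W)-H(W|M)-\tfrac12H(A|M,W),\\[4pt]
I(M;Z_1)&=I(M;W)+I(M;B,T|W)\\
&\stackrel{(b)}\ge n|B_0|-d(W)-H(W|M)+I(A;B,T|W)-H(A|M,W),\\[4pt]
I(M;Z_2)&\stackrel{(c)}\ge\tfrac12H(B_0,W)-H(B_0,W|M)\\
&\stackrel{(d)}\ge\tfrac12d(B_0|W)-\tfrac12d(W)-H(W|M).
\end{align*}
Here (a) applies \eqref{eq:half} to $W'+GA_1$ with $\Omega=(M,A_0,W)$; (b) uses $I(A;B,T|W)\le I(M;B,T|W)+H(A|M,W)$; (c) applies \eqref{eq:half} to $B_0+G'W$; and (d) uses $H(B_0|W,M)\le H(B_0|W)$ and $|W|=|B_0|$.

In $2I(M;Y)-I(M;Z_1)-I(M;Z_2)$, the terms $H(W|M)$ and $H(A|M,W)$ cancel. Dropping nonpositive terms leaves the upper bound
\[
n(2c-|B_0|)-\tfrac12d(A_0|W)-\tfrac12d(B_0|W)-I(A;B|W)-I(S;T|B,W).
\]
This is an average over the values of $W$. By \eqref{eq:D1} and the converse form of \eqref{eq:inner}, we obtain
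\begin{equation}
J\le J_0+\sup\tfrac1n\,[D(T|B)-\mathcal E],\label{eq:J}
\end{equation}
where the supremum is over all $n$ and all joint laws of $(A,B)$.

\emph{Recovering permutations from a good code.} Suppose that for some $n$ and some law,
\begin{equation}
D(T|B)-\mathcal E\ge(1-\rho^2)\,m\kappa\theta^2\nu,\qquad\nu:=2n.\label{eq:good}
\end{equation}
By Lemma~\ref{lem:ext}, every probe has deficiency at most $d_*:=\theta^2n+4\mathcal E$ given $B$. Number the pairs $e=1,\ldots,m$. Let $T_e$ be the part of $T$ that comes from pair $e$, and let $\Omega_e=(B,T_1,\ldots,T_{e-1})$. Then $D(T|B)=\sum_eD(T_e|\Omega_e)$.

Let $\varphi\in\{f_e,g_e\}$. By \eqref{eq:D2},
\[
d(\varphi|\Omega_e)\le d_*+D(T_1,\ldots,T_{e-1}|B,\varphi).
\]
Expand the last term by the chain rule over the vectors $\varphi'$ of the earlier pairs. Each $(\varphi,\varphi')$ is a probe, so $d(\varphi'|B,\varphi)\le d_*$. By \eqref{eq:D2}, conditioning on the preceding outputs adds at most $4mn\theta$ to this deficiency. Then \eqref{eq:D3} gives
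\begin{equation}
d(\varphi|\Omega_e)\le d_*+2m\theta(d_*+4mn\theta)\le C(\theta^2n+\mathcal E).\label{eq:dprime}
\end{equation}
Substituting into \eqref{eq:pair} and noting that $\theta\rho^2=2\ln2\cdot\rho^2\kappa$, we get
\begin{equation}
D(T_e|\Omega_e)\le(1+C\rho^2)\kappa\theta^2\nu+C\theta\mathcal E.\label{eq:each}
\end{equation}

Take $\rho$ so small that $Cm\theta\le1/2$ for the constant in \eqref{eq:each}. Summing \eqref{eq:each} over $e$ and comparing with \eqref{eq:good} gives $\mathcal E\le C\rho^2\kappa\theta^2\nu$. Subtracting from \eqref{eq:good} the bounds \eqref{eq:each} for all pairs but one then gives
\[
D(T_e|\Omega_e)\ge(1-C\rho^2)\kappa\theta^2\nu\qquad\text{for every }e.
\]
In addition, $d_*$ and the deficiencies in \eqref{eq:dprime} are at most $C\theta^2\nu$. Lemma~\ref{lem:rig} thus applies to each pair with $\Omega=\Omega_e$. It provides an independently drawn observation $\Omega_e'$ and a permutation matrix $\Pi_e$.

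Let $\Omega^*=(B,T,\Omega_1',\ldots,\Omega_m')$. Then, for small $\rho$,
\[
H(g_e+\Pi_ef_e|\Omega^*)\le\nu\,h(C\rho),\qquad d(L_tS|\Omega^*)\le d_*+C\theta n\le C\theta n,
\]
where the second bound uses \eqref{eq:D2}. By Lemma~\ref{lem:test}(b), there are $n\times n$ partial permutation matrices at which all the polynomials have rank at most $C[h(C\rho)+\theta]n$.

The constants are computable and do not depend on $n$, $\rho$ or $k$. We can therefore compute a rational $\rho$ that meets the smallness requirements above and makes this rank less than $\eta n$. With this $\rho$, Lemma~\ref{lem:poly} shows that \eqref{eq:good} is impossible when $\TM$ does not halt. Together with \eqref{eq:J}, this proves \eqref{eq:no}.

\emph{Amplifying the gap.} Choose $N$ with $2Nm\rho^2\kappa\theta^2\ge4$, and group $N$ uses of \eqref{eq:ch} into one. The new channel has $C_\Sigma=Nc$. Since the bounds in \eqref{eq:yes} and \eqref{eq:no} are computable real numbers, we can find an integer $\tau$ with
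\[
N[J_0-c+(1-\rho^2)2m\kappa\theta^2]\le\tau\le N[J_0-c+2m\kappa\theta^2]-1 .
\]
Here $\tau\ge0$, because $J_0-c=|A|-4m\theta\psi(\rho)>0$. If $\TM$ halts, the input law above and \eqref{eq:inner} give $(\tau+1,C_\Sigma-\tau-1)\in\mathcal R$. Otherwise \eqref{eq:no} gives $J\le C_\Sigma+\tau$. This completes the proof of Theorem~\ref{thm:main}. \hfill$\square$

\section{Concluding Remarks}\label{sec:con}

The secrecy capacity region of the two-level security wiretap channel is single-letter when the legitimate receiver is comparable with either eavesdropper. We have shown that without such an assumption it cannot be approximated by any algorithm. Thus the extra Markov condition in \cite[Th.~3]{LLB} cannot be removed by a better coding scheme or a better converse. The negative result carries over to more than two security levels, by adding eavesdroppers with constant outputs and messages of rate zero.

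The result has two limitations. First, the alphabets grow with the Turing machine, so it says nothing about small alphabets or about the multiple-antenna Gaussian problem posed in \cite{LLB}. Second, it does not exclude descriptions whose auxiliary random variables have no computable cardinality bound, such as the regularization of \eqref{eq:inner} or first-order formulas of the kind studied in \cite{Li21}. It does show that no such description can be evaluated in general.

\appendix

\section{Proof of Lemma~\ref{lem:poly}}\label{app:poly}

Take the data of Theorem~\ref{thm:bclv}. The variables are $P_s$ and $P_{s^{-1}}$ for $s\in\mathcal G$, and $E_\chi$ for each \emph{color} $\chi=(\mathcal W,i)\in\mathcal A\times\{0,\ldots,2|\mathcal K|\}$. For a word $w$, let $P_w$ be the corresponding product of variables. The polynomials are
\[
P_sP_{s^{-1}}+1,\qquad1+\sum_\chi E_\chi,\qquad P_wE_\chi+E_\chi\ \ (w\in\mathcal W),\qquad E_\chi P_wE_\chi\ \ (w\in\mathcal K\setminus\mathcal W),
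\]
for all $s$ and all $\chi=(\mathcal W,i)$.

Suppose that all points of an action $\sigma$ are accepted. Join $x$ to $\sigma(w)x$ whenever $w\in\mathcal K$ and $\sigma(w)x\neq x$. This graph has degree at most $2|\mathcal K|$, so it has a proper coloring $i(x)$ with $2|\mathcal K|+1$ values. Give $x$ the color $(\{w\in\mathcal K:\sigma(w)x=x\},i(x))$. Let $E_\chi$ be the diagonal projection onto the points of color $\chi$, and let $P_{s^{\pm1}}$ be the matrix of $\sigma(s^{\pm1})$. Then all the polynomials vanish.

Conversely, suppose that all the polynomials have rank less than $\eta n$ at some partial permutation matrices. A sum of $\mu$ monomials has at most $\mu$ nonzero entries in each row and column. Choosing columns with disjoint supports greedily shows that it has at most $\mu^2$ times its rank nonzero columns. So for all but $C\eta n$ points $x$, every polynomial annihilates the unit vector $\mathbf e_x$.

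Let $\sigma(s^{-1})$ be any permutation extending $P_{s^{-1}}$, and let $\sigma(s)$ be its inverse. By the first family of polynomials, $P_{s^{\pm1}}$ agrees with $\sigma(s^{\pm1})$ outside $C\eta n$ columns. The same therefore holds for $P_w$ and $\sigma(w)$, $w\in\mathcal K$.

Take $x$ outside all the exceptional sets. The second polynomial provides a color $\chi=(\mathcal W,i)$ with $E_\chi\mathbf e_x=\mathbf e_x$. The third family gives $\sigma(w)x=x$ for $w\in\mathcal W$, and the fourth gives $\sigma(w)x\ne x$ for $w\in\mathcal K\setminus\mathcal W$. So $x$ is accepted. Choosing $\eta$ with $C\eta<\lambda$ completes the proof.

\section{Proof of Lemma~\ref{lem:ext}}\label{app:ext}

Fix a level $t$, and put $a=k^t$, $b=k^{r+1-t}$ and $\delta_0=\delta/16$.

\emph{Choice of the extractor.} We use the probabilistic argument of \cite{CG}. Let $\chi:\F^a\times\F^b\rightarrow\{\pm1\}$ be uniformly random. Fix a set $\mathcal U\subseteq\F^a$ of size at most $2^{a/2}$, a set $\mathcal V\subseteq\F^b$ of size at most $2^{b/2}$, and signs $\varsigma_y$ for $y\in\mathcal V$. By Hoeffding's inequality, $\sum_{x\in\mathcal U,y\in\mathcal V}\varsigma_y\chi(x,y)$ exceeds $\delta_02^{(a+b)/2}$ with probability at most $\exp(-\delta_0^22^{(a+b)/2}/2)$. There are at most $2^{(a+1)2^{a/2}+(b+2)2^{b/2}}$ choices, and $k\le a,b\le k^r$. So for all sufficiently large $k$, some $\chi$ avoids all these events, and it can be found by exhaustive search. Negating $\chi$ if necessary, assume $\chi(0,0)=1$, and define $\Ext_t$ by $\chi=(-1)^{\Ext_t}$. By convexity,
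\begin{equation}
\sum_yq(y)\Big|\sum_xp(x)\chi(x,y)\Big|\le\delta_0\label{eq:disc}
\end{equation}
for all weights $0\le p\le2^{-a/2}$ and $0\le q\le2^{-b/2}$, each of total mass at most one.

\emph{A single-letter inequality.} Let $(\alpha,\beta)\in\F^a\times\F^b$ have any joint law. Call a value of $\alpha$ \emph{heavy} if its probability exceeds $2^{-a/2}$. There are fewer than $2^{a/2}$ heavy values, so their total probability is at most $2(d(\alpha)+1)/a$. The same holds for $\beta$. Let $\mu(y)=\E[\chi(\alpha,y)|\beta=y]$ and $\mu_0(y)=\E\chi(\alpha,y)$. By \eqref{eq:disc},
\[
\E|\mu_0(\beta)|\le\delta_0+2(d(\alpha)+1)/a+2(d(\beta)+1)/b .
\]
By Pinsker's inequality, $\E(\mu(\beta)-\mu_0(\beta))^2\le2\ln2\cdot I(\alpha;\beta)$. Since $\psi(\mu)\le\mu^2\le2(\mu-\mu_0)^2+2|\mu_0|$, we obtain
\begin{equation}
d(\Ext_t(\alpha,\beta)|\beta)\le2\delta_0+\frac8k+3I(\alpha;\beta)+\frac4ad(\alpha)+\frac4bd(\beta).\label{eq:single}
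\end{equation}

\emph{The chain rule.} The rest is a direct-sum argument in the style of \cite{BJKS}. We omit the superscript $n$, and let $N_0$ be the total number of slots per letter. Let $B^*$ collect the $B$-inputs of all slots of level above $t$. Let $A^*$ collect the $A$-inputs of all slots of level below $t$ and the outputs of all slots of level above $t$. Then $A^*$ is a function of $(A,B^*)$, and
\[
H(B^*)\le nN_0b/k,\qquad H(A^*)\le nN_0a/k .
\]
List the inputs of the $nd_t\le4n$ pinned slots of level $t$ as $(\alpha_i,\beta_i)$, and their outputs as $\xi=(\xi_i)$. The pair $(B,A^*)$ determines the outputs of all the other levels, and $L_t$ annihilates the vectors of the free slots of level $t$. Hence $L_tS$ equals $\xi$ plus a function of $(B,A^*)$. With $\Omega_i=(B^*,A^*,\alpha_1,\ldots,\alpha_{i-1})$, it follows that
\[
d(L_tS|B)\le d(\xi|B,A^*)\le\sum_id(\xi_i|B,\Omega_i)\le\sum_i\big[d(\xi_i|\beta_i,\Omega_i)+I(\alpha_i;B|\beta_i,\Omega_i)\big].
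\]
Apply \eqref{eq:single} conditionally on $\Omega_i$. The mutual information terms add up to at most
\[
3\sum_iI(\alpha_i;B|\Omega_i)\le3I(A;B|B^*,A^*)\le3I(A;B|B^*)\le3I(A;B),
\]
because $A^*$ is a function of $(A,B^*)$ and $B^*$ is a function of $B$. For the deficiency terms,
\begin{align*}
\sum_id(\alpha_i|\Omega_i)&\le d(A_0|B^*,A^*)\le d(A_0)+I(A;B)+nN_0a/k\\
\sum_id(\beta_i|\Omega_i)&\le d(B_0|A,B^*)\le d(B_0)+I(A;B)+nN_0b/k,
\end{align*}
where the second line uses the fact that $\Omega_i$ is a function of $(A,B^*)$. Altogether,
\[
d(L_tS|B)\le n\Big[8\delta_0+\frac{32+8N_0}k\Big]+\Big(3+\frac8k\Big)I(A;B)+\frac4k\,[d(A_0)+d(B_0)] .
\]
Since $N_0$ does not depend on $k$, this is at most $\delta n+4\mathcal E$ for large $k$.

\section{Proof of Lemma~\ref{lem:rig}}\label{app:rig}

In this appendix, $C$ denotes constants computable from $C_1$. We first condition on a sparse sample to reduce correlations, an idea from \cite{Mon,RT}. We then fit an orthogonal matrix to the covariances, and round it to a permutation by the argument for the Friedgut--Kalai--Naor theorem \cite{FKN} given in \cite[Ch.~9]{ODo}.

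\emph{Second derivatives.} Let $\Delta(s,t)=D(K_sf,K_tg|\Omega)$. Suppose each coordinate $\alpha$ of $(f,g)$ is given its own probability of being kept. The relative entropy is then multilinear in these probabilities. Its mixed derivative for coordinates $\alpha\ne\beta$ is the mutual information $I_{\alpha\beta}\ge0$ between their noisy versions, given $\Omega$ and the outputs of all other coordinates. Hence
\[
\partial_s\partial_t\Delta=\sum_{\alpha\in f,\ \beta\in g}I_{\alpha\beta},\qquad\partial_s^2\Delta=\sum_{\alpha,\beta\in f,\ \alpha\ne\beta}I_{\alpha\beta},
\]
and similarly for $\partial_t^2\Delta$. In particular, $\Delta$ is convex in each variable. We claim that
\begin{equation}
|\Delta(s,t)-\kappa st\nu|\le C\rho^2\kappa\theta^2\nu\qquad\text{for }s,t\in[\theta,4\theta].\label{eq:bil}
\end{equation}
The upper bound follows from \eqref{eq:pair}. For the lower bound, convexity gives
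\[
\Delta(s,t)\ge\frac s\theta\Delta(\theta,t)-3\Delta(0,t),\qquad\Delta(\theta,t)\ge\frac t\theta\Delta(\theta,\theta)-3\Delta(\theta,0),
\]
and both subtracted terms are at most $C\rho^2\kappa\theta^2\nu$ by \eqref{eq:pair}.

Now average over $(s,t)\in[2\theta,3\theta]^2$. The average of $\partial_s\partial_t\Delta$ is $\theta^{-2}$ times the alternating sum of $\Delta$ over the four corners. By convexity, the average of $\partial_s^2\Delta$ over $s$ is at most
\[
\theta^{-2}[\Delta(4\theta,t)-\Delta(3\theta,t)-\Delta(2\theta,t)+\Delta(\theta,t)].
\]
So \eqref{eq:bil} yields
\begin{equation}
\E\,\partial_s\partial_t\Delta\ge(1-C\rho^2)\kappa\nu,\qquad\E\,\partial_s^2\Delta+\E\,\partial_t^2\Delta\le C\rho^2\kappa\nu.\label{eq:der}
\end{equation}

\emph{Covariances.} From now on write bits as real signs $\pm1$, and let $\omega$ denote the value of $(\Omega,\Omega')$. Take two coordinates $\alpha\ne\beta$ that are erased in $\Omega'$. Let $\mu_\alpha,\mu_\beta$ be their means and $c_{\alpha\beta}$ their covariance given $\omega$. The joint law of their noisy versions, divided by the product of its marginals, is
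\[
1+\frac{\rho^2c_{\alpha\beta}\,xy}{(1+\rho\mu_\alpha x)(1+\rho\mu_\beta y)},\qquad x,y\in\{\pm1\}.
\]
This ratio is $1+O(\rho^2)$, and the corresponding $\chi^2$-divergence is $\rho^4c_{\alpha\beta}^2/[(1-\rho^2\mu_\alpha^2)(1-\rho^2\mu_\beta^2)]$. The mutual information given $\omega$ is therefore $(1+O(\rho^2))\kappa c_{\alpha\beta}^2$, with an absolute implied constant.

Let $\bar f,\bar g$ be obtained from $f,g$ by subtracting the conditional means and setting the coordinates kept in $\Omega'$ to zero. Let $\Sigma_f$, $\Sigma_g$ and $\Sigma=\E[\bar g\bar f^{\,T}|\omega]$ be their conditional covariance matrices. Let $N_f,N_g$ be the off-diagonal parts of $\Sigma_f,\Sigma_g$. Any two coordinates are both erased with probability at least $1-6\theta$, independently of the other outputs. So \eqref{eq:der} becomes
\begin{equation}
\E\|\Sigma\|_F^2\ge(1-C\rho^2)\nu,\qquad\E\|N_f\|_F^2+\E\|N_g\|_F^2\le C\rho^2\nu,\label{eq:frob}
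\end{equation}
where $\|\cdot\|_F$ is the Frobenius norm.

\emph{An orthogonal fit.} Take a singular value decomposition $\Sigma=\sum_{i=1}^\nu\sigma_iy_ix_i^T$, and let $O=\sum_iy_ix_i^T$. This is an orthogonal matrix determined by $\omega$. The diagonal entries of $\Sigma_f$ and $\Sigma_g$ are at most one, so
\[
\sigma_i\le\tfrac12(x_i^T\Sigma_fx_i+y_i^T\Sigma_gy_i)\le1+\epsilon_i,\qquad\epsilon_i:=\tfrac12(|x_i^TN_fx_i|+|y_i^TN_gy_i|).
\]
By \eqref{eq:frob}, $\E\sum\epsilon_i^2\le C\rho^2\nu$, and hence $\E\sum\epsilon_i\le C\rho\nu$. Since $\sigma_i^2\le\sigma_i+\epsilon_i+\epsilon_i^2$, \eqref{eq:frob} also gives $\E\sum\sigma_i\ge(1-C\rho)\nu$. Consequently,
\[
\E\|\bar g-O\bar f\|^2\le2\nu-2\,\E\sum_i\sigma_i\le C\rho\nu .
\]

By \eqref{eq:D2}, $f$ and $g$ have deficiency at most $C\theta\nu$ given $(\Omega,\Omega')$. By subadditivity of entropy and Pinsker's inequality, the squares of their conditional means have expected sum at most $C\theta\nu$. Thus $\E\|f-\bar f\|^2+\E\|g-\bar g\|^2\le C\theta\nu$.

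Marton's transportation inequality \cite{Mar} states that a vector in $\F^\nu$ of deficiency $d$ can be coupled with a uniform vector at expected Hamming distance at most $\sqrt{\nu d\ln2/2}$. Applying it for each $\omega$ gives a sign vector $f^*$, uniform given $\omega$, with $\E\|f-f^*\|^2\le C\rho^2\nu$. Combining these bounds,
\begin{equation}
\E\|g-Of^*\|^2\le C\rho\nu.\label{eq:fit}
\end{equation}

\emph{Rounding.} Fix $\omega$ and a row $o$ of $O$, say the $j$th. Let $\ell=\langle o,f^*\rangle$ and $\varepsilon_j=\E[(\ell-g_j)^2|\omega]$. Norms in this step are moments given $\omega$. Since $g_j^2=1$, the Cauchy--Schwarz inequality gives $\|\ell^2-1\|_1\le2\sqrt{\varepsilon_j}$. A polynomial $q$ of degree two in uniform signs satisfies $\|q\|_4\le3\|q\|_2$ by Bonami's lemma \cite[Ch.~9]{ODo}, and so $\|q\|_2\le9\|q\|_1$ by H\"older's inequality. Therefore
\[
2\big(1-\max_io_i^2\big)\le2\Big(1-\sum_io_i^4\Big)=\|\ell^2-1\|_2^2\le324\,\varepsilon_j .
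\]

If $\max_io_i^2>1/2$, round the row to the nearest signed unit vector, which is at squared distance at most $324\varepsilon_j$. The columns of $O$ have norm one, so different rows of this kind use different columns. Every other row has $324\varepsilon_j\ge1$. Fill in those rows arbitrarily to obtain a signed permutation matrix $\hat\Pi$. Then
\[
\E\big[\|(O-\hat\Pi)f^*\|^2\,\big|\,\omega\big]=\|O-\hat\Pi\|_F^2\le1296\sum_j\varepsilon_j .
\]
With \eqref{eq:fit} and the bound on $\E\|f-f^*\|^2$, this gives $\E\|g-\hat\Pi f\|^2\le C\rho\nu$. Let $\Pi$ be the permutation underlying $\hat\Pi$, and let $v$ record its signs. In binary notation, $g+\Pi f+v$ then has expected weight at most $C\rho\nu$, which proves the lemma.

\end{document}
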